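\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Calibrated Local Stochastic Volatility Models]{Long Time Existence and Regularity for Calibrated Local Stochastic Volatility Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
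We consider the McKean--Vlasov equation that calibrates a stochastic volatility model to a given local volatility surface. For every adapted variance process with values in a compact subinterval of $(0,\infty)$ we construct a solution for all times. The size of the interval and the correlation with the asset are arbitrary, and the variance need not be Markovian. Under a moment condition on its increments we prove that the leverage function is H\"older continuous. This yields strong solutions for diffusion and regime switching models and for rough models with Hurst index above $1/4$.
\end{abstract}
\maketitle

\section{Introduction}

A calibrated local stochastic volatility (LSV) model is a solution $(X,\ell)$ of
\begin{eqnarray}
dX_t&=&\sqrt{V_t}\,\ell(t,X_t)\,dW_t-\tfrac12V_t\,\ell^2(t,X_t)\,dt,\label{e1}\\
\ell^2(t,X_t)\,\E[V_t\,|\,X_t]&=&\sigma^2(t,X_t).\label{e2}
\end{eqnarray}
Here $X$ is the logarithm of an asset price, $V$ is a given variance process, $\sigma$ is Dupire's local volatility \cite{Du}, and $\ell$ is called the leverage function. By Gy\"ongy's theorem \cite{Gy,BS} and one-dimensional weak uniqueness \cite[Exercise 7.3.3]{SV}, $X_t$ then has the same law as in the local volatility model, the case $V\equiv1$. The model therefore reproduces all European option prices. Such models are in wide use and are routinely simulated \cite{GH}. Whether \eqref{e1}-\eqref{e2} has a solution is a well-known open problem, see \cite{GH,JZ,LSZ}. The obstacle is that the conditional expectation is not continuous under weak convergence of laws.

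We settle the existence problem for variance processes that are bounded above and below. The data are:
\begin{itemize}
\item a filtered probability space $(\Omega,\cF,(\cF_t),\mathbb P)$ satisfying the usual conditions, an $(\cF_t)$-Brownian motion $W$ and an $\cF_0$-measurable real random variable $X_0$;
\item a progressively measurable process $V$ with values in $K=[\lambda_-,\lambda_+]\subset(0,\infty)$;
\item a Borel function $\sigma$ on $(0,\infty)\times\R$ with $0<\inf\sigma\le\sup\sigma<\infty$.
\end{itemize}
A {\em weak solution} consists of a bounded positive Borel function $\ell$ and a probability measure $\Q$ on $\Omega\times C([0,\infty))$ with first marginal $\mathbb P$. We require that all $(\cF_t)$-martingales remain martingales in the product filtration, and that the second coordinate $X$ starts at $X_0$, solves \eqref{e1} and satisfies \eqref{e2} for almost every $t$. The solution is {\em strong} if $X$ coincides a.s.\ with an $(\cF_t)$-adapted process on $\Omega$.

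Our approach to regularity follows the strategy of Roidos and Schrohe \cite{RS} for the porous medium equation on conic manifolds. They first prove a H\"older estimate of De Giorgi type, which needs no continuity of the diffusion coefficient. They then use it to freeze the coefficient and apply linear maximal regularity with uniform constants. In our problem the unknown is the conditional law of $V_t$ given $X_t=x$. It solves an infinite, strongly coupled system, to which scalar H\"older estimates do not apply. We overcome this with the Stieltjes transform. Up to small errors, it turns the system into a family of scalar equations which depends holomorphically on a parameter. The same transform reveals a monotonicity property that gives weak solutions.

\begin{theorem}\label{main}
Let the data be as above. Then:

{\rm (a)} The problem \eqref{e1}-\eqref{e2} has a weak solution on $[0,\infty)$.

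{\rm (b)} Suppose in addition that $\sigma$ is smooth and that, for some $q\ge2$ and $\beta\in(0,1)$,
\begin{equation}\label{mom}
\E|V_t-V_s|^q\le C_T|t-s|^{(1+q\beta)/2},\qquad 0\le s,t\le T,\quad T>0.
\end{equation}
Then the leverage function of every weak solution agrees almost everywhere with an element of $C^{\beta/2,\beta}_{\rm loc}((0,\infty)\times\R)$.

{\rm (c)} If the assumptions of {\rm (b)} hold with $\beta\ge\frac12$, then every weak solution is strong, and $X$ is pathwise determined by $\ell$.
\end{theorem}

\begin{remark}\rm
(a) Nothing is assumed about $\lambda_+/\lambda_-$ or about the dependence between $V$ and $W$. The initial value may be deterministic.

(b) Part (c) applies whenever $\E|V_t-V_s|^2\le C_T|t-s|$. This includes finite Markov chains. It also includes $V=f(Y)$, where $f:\R^d\to K$ is Lipschitz and $Y$ is a diffusion with coefficients of linear growth and square integrable initial value. If $Y$ is instead a fractional Brownian motion or a Riemann--Liouville process with Hurst index $H\le\frac12$, then \eqref{mom} holds for every $\beta<2H$ and large $q$. So (b) applies for all such $H$, and (c) for $H>\frac14$.

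(c) We do not prove that $\ell$ is unique. Nor do we treat variance processes that approach $0$ or $\infty$, or whose dynamics depend on $X$.
\end{remark}

\subsubsection*{Outline of the paper}
Section 2 introduces the Stieltjes transform of the conditional law and derives a compactness criterion. Section 3 treats a linear scalar equation with measurable coefficient. In Section 4 we deduce a Liouville theorem and a H\"older estimate for the nonlinear system. Theorem \ref{main} is proved in Section 5. Part (a) uses only Section 2.

\subsubsection*{Related work}
Abergel and Tachet \cite{AT} solved a version of the forward equation for short times and nearly constant variance. Jourdain and Zhou \cite{JZ} obtained weak solutions for regime switching models under an algebraic condition on the finitely many values of $V$; their jump rates may depend on $X$. Lacker, Shkolnikov and Zhang \cite{LSZ} constructed stationary solutions for a factor driven by an independent noise. Djete \cite{Dj} treated diffusion factors under a quantitative restriction on the coefficients. Mustapha \cite{Mu} proved strong existence and uniqueness for a factor with finitely many values in a small range. For regularized versions of \eqref{e2} see \cite{BBBS}. We know of no earlier existence or regularity result for an arbitrary bounded variance process.

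With finitely many regimes, the nonlinearity below is the flux of a Temple system \cite{Te}, as in electrophoresis. Bothe \cite{Bo} recently combined Stieltjes coordinates, De Giorgi estimates and maximal regularity for a class of Maxwell--Stefan systems with finitely many components. The sources of other techniques are named where they are used.

\section{Preliminary Results}

We write $\cR=(1-\partial_x^2)^{-1}$ for convolution with $\frac12e^{-|x|}$. Both $\cR$ and $\partial_x\cR$ map finite measures boundedly into $L^\infty(\R)\cap BV(\R)$.

\subsection{Stieltjes transforms}
Fix a circle $\Gamma\subset\{\Re z>0\}$ which encloses $K$, and let $\HH=L^2(\Gamma,|dz|)$. Let $\cM\subset\HH$ be the set of all functions
$$
A(z)=\int_K\frac{d\nu(\lambda)}{\lambda-z},\qquad \nu\text{ a probability measure on }K.
$$
The set $\cM$ is convex and compact. Its elements are holomorphic in $\C\setminus K$ and equicontinuous on $\Gamma$. The bounded linear functional $m(A)=-\frac1{2\pi i}\oint_\Gamma zA(z)\,dz$ on $\HH$ gives the mean of $\nu$. For $A\in\cM$ put
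$$
G_A(z)=1+zA(z)=\int_K\frac{\lambda\,d\nu(\lambda)}{\lambda-z},\qquad B(A)=\frac{G_A}{m(A)}\in\cM .
$$
The function $G_A$ has no zeros in $\C\setminus K$: its imaginary part is nonzero for nonreal $z$, and the integrand has a fixed sign for real $z$. Moreover, $G_A(0)=1$ and $zG_A(z)\to-m(A)$ as $z\to\infty$. By compactness, the scalar products
$$
\langle Z,Z'\rangle_A=\int_\Gamma Z\,\overline{Z'}\,|G_A|^{-2}\,|dz|,\qquad A\in\cM,
$$
define uniformly equivalent norms on $\HH$.

We will see in Section 5 that, on small scales, the transform $A(t,x)$ of the conditional law of $V_t$ approximately solves the {\em frozen system}
\begin{equation}\label{frozen}
\partial_tA=\partial_x^2B(A).
\end{equation}

\begin{lemma}\label{mono}
There are $c,C>0$ such that for every $A'\in\cM$ there exists $L\in\mathcal L(\HH)$ with $\|L\|\le C$ and
$$
\Re\langle LZ,Z\rangle_{A'}\ge c|Z|_\HH^2\quad(Z\in\HH),\qquad B(A)-B(A')=\frac{L(A-A')}{m(A)}\quad(A\in\cM).
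$$
\end{lemma}

\begin{proof}
Let $\HH_0$ be the closed linear span of $\cM-A'$, and define $LZ=zZ-m(Z)B(A')$ on $\HH_0$. For $A\in\cM$,
$$
L(A-A')=G_A-G_{A'}-(m(A)-m(A'))B(A')=m(A)\big(B(A)-B(A')\big).
$$
In particular $L\HH_0\subset\HH_0$. A linear combination $Z$ of elements of $\cM-A'$ is $O(z^{-2})$ at infinity. Hence $F=Z/G_{A'}$ is holomorphic outside $K$ and vanishes at infinity, so that $\int_\Gamma F\,|dz|=0$. It follows that
$$
\Re\langle LZ,Z\rangle_{A'}=\Re\int_\Gamma\Big(zF-\frac{m(Z)}{m(A')}\Big)\overline F\,|dz|=\int_\Gamma(\Re z)|F|^2\,|dz|\ge c|Z|_\HH^2 .
$$
We extend $L$ by the identity on the $\langle\cdot,\cdot\rangle_{A'}$-orthogonal complement of $\HH_0$.
\end{proof}

\subsection{Compactness}
Let $O$ be a bounded open rectangle in the $(t,x)$-plane, and let $h_n\ge0$ tend to zero. Put $D_hu=(u(t)-u(t-h))/h$ for $h>0$ and $D_0=\partial_t$.

\begin{definition}
A bounded sequence $(u_n,w_n)$ in $L^2(O;\C)^2$ is {\em exact} if
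\begin{equation}\label{exact}
D_{h_n}u_n=\partial_x^2w_n+\partial_xf_n+g_n,\qquad f_n,g_n\text{ bounded in }L^2(O),
\end{equation}
wherever the left hand side is defined, and if for $h_n>0$ the function $u_n$ is constant in $t$ on each interval $((k-1)h_n,kh_n]$. It is {\em admissible} if for every $\ve>0$ there is an exact sequence whose $L^2$-distance from it is at most $\ve$ for large $n$.
\end{definition}

The next lemma is a one-sided form of compensated compactness \cite{Ta}.

\begin{lemma}\label{divcurl}
If an admissible sequence $(u_n,w_n)$ converges weakly to $(u,w)$, then
$$
\limsup_{n\to\infty}\ \Re\int_O\zeta^2(w_n-w)\overline{(u_n-u)}\le0\qquad\text{for all real }\zeta\in C_c^\infty(O).
$$
\end{lemma}

\begin{proof}
By approximation and passage to subsequences we may assume that the sequence is exact. We multiply $u_n$ and $w_n$ by $\zeta$, or by its piecewise constant interpolation in time if $h_n>0$. The new sequence is exact on $\R^2$ and has supports in a fixed compact set. Keeping the notation, we have to show that $\limsup\Re\int w_n\bar u_n\le\Re\int w\bar u$.

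Let $(\tau,\xi)$ be the Fourier variables. The symbol of $D_h$ has non-negative real part. Thus \eqref{exact} gives
$$
\xi^2\Re\big(\hat w_n\overline{\hat u_n}\big)\le(|\xi||\hat f_n|+|\hat g_n|)|\hat u_n|,
$$
and the region $|\xi|>R\ge1$ contributes at most $C/R$ to $\Re\int w_n\bar u_n$.

Let $v_n$ be the part of $u_n$ with frequencies $|\xi|\le R$. Then $D_{h_n}v_n$ is bounded in $L^2$. Using the step structure if $h_n>0$, we get $\|v_n(\cdot+s)-v_n\|_{L^2}\le C_R(|s|+h_n)$. Hence the $L^2$-norm of $\hat v_n$ on $|\tau|>R'$ is at most $C_R(1/R'+h_n)$. Since $\hat u_n\to\hat u$ pointwise and boundedly, $v_n$ converges strongly. We let $n\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proposition}\label{comp}
Let $0\le P\in L^2(O)$, and let $\kappa$ be measurable with $0<\inf\kappa\le\sup\kappa<\infty$. Let $A_n:O\to\cM$ converge weakly to $A$ in $L^2(O;\HH)$. If $(PA_n(z),\kappa PB(A_n)(z))$ is admissible for every $z\in\Gamma$, then $P(A_n-A)\to0$ in $L^2(O;\HH)$.
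\end{proposition}

\begin{proof}
By convexity $A$ takes values in $\cM$. By equicontinuity $A_n(z)\rightharpoonup A(z)$ for every $z\in\Gamma$. Set
$$
q_n(z)=\kappa P^2\Re\Big[\big(B(A_n)-B(A)\big)(z)\,\overline{(A_n-A)(z)}\Big].
$$
In the conclusion of Lemma \ref{divcurl}, $w$ can be replaced by any fixed element of $L^2(O)$. Hence $\limsup\int\zeta^2q_n(z)\le0$. As $|q_n|\le CP^2$, this remains true with any bounded measurable weight $\psi\ge0$ in place of $\zeta^2$. We take $\psi=|G_A(z)|^{-2}$, integrate over $\Gamma$ and use Fatou's lemma. This gives
$$
\limsup_{n\to\infty}\int_O\kappa P^2\Re\langle B(A_n)-B(A),A_n-A\rangle_A\le0 .
$$
By Lemma \ref{mono} the integrand is at least $cP^2|A_n-A|_\HH^2$.
\end{proof}

\section{The Linear Equation with Measurable Coefficient}

Let $\R^2_-=(-\infty,0)\times\R$ and $Q_r=(-r^2,0)\times(-r,r)$. We denote the mean of $U$ over $Q_r$ by $[U]_r$ and put $\|U\|_r=[\,|U|^2]_r^{1/2}$. We study
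\begin{equation}\label{lin}
\partial_tU=\partial_x^2(bU).
\end{equation}
Fix $\Lambda\ge2$. Unless indicated otherwise, constants in this section depend only on $\Lambda$.

\begin{lemma}[Maximal $L^2$-regularity]\label{L2}
Let $b:\R^2_-\to\C$ be measurable with $|b|\le2\Lambda$ and $\Re b\ge1/(2\Lambda)$. Let $f\in L^2(\R^2_-)$ vanish for $t<t_0$. Then $\partial_tU=\partial_x^2(bU+f)$ has a unique solution $U\in L^2(\R^2_-)$ vanishing for $t<t_0$, and $\|U\|_{L^2}\le2\Lambda\|f\|_{L^2}$.
\end{lemma}

\begin{proof}
Take $U=\partial_x\phi$, where $\phi$ is the energy solution of $\partial_t\phi=\partial_x(b\,\partial_x\phi+f)$, $\phi(t_0)=0$. Testing with $\phi$ gives the bound. For uniqueness, test the homogeneous equation with $\cR U$ and apply Gronwall's lemma.
\end{proof}

If $b$ equals a constant $b_\infty$ outside some $Q_R$, we put $\Pi_b=1+U$, where $U$ is the solution for $f=b-b_\infty$. Thus $\Pi_b$ solves \eqref{lin} in $\R^2_-$ and equals $1$ for $t<-R^2$. By Lemma \ref{L2}, $\Pi_b-1\in L^2$ depends continuously on $b$ under a.e.\ convergence with $R$ and $b_\infty$ fixed. A Neumann series shows that $\Pi_{zb}$ depends holomorphically on $z$.

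The next theorem is a version of the theory of normalized adjoint solutions of Bauman \cite{Ba} and Escauriaza \cite{Es}. We prove the form that we need. The choice of scale in Step 1 goes back to Safonov and Yuan \cite{SY}.

\begin{theorem}[H\"older estimate for quotients]\label{quot}
Let $\Lambda^{-1}\le b\le\Lambda$ be real, measurable and constant outside $Q_R$, and let $\Pi=\Pi_b$. There are $C,\alpha>0$ such that for all $r>0$:

{\rm (a)} $\Pi\ge0$, $[\Pi]_R\ge1/C$ and $0<\|\Pi\|_{2r}\le C[\Pi]_r$.

{\rm (b)} If $U\in L^2(Q_r)$ solves \eqref{lin} and $0<\theta\le\frac18$, then there is a $d\in\C$ with
$$
|d|\le C\frac{\|U\|_r}{\|\Pi\|_r},\qquad \frac{\|U-d\,\Pi\|_{\theta r}}{\|\Pi\|_{\theta r}}\le C\theta^\alpha\frac{\|U\|_r}{\|\Pi\|_r}.
$$

{\rm (c)} If moreover $U\ge1$ in $Q_r$, then $\Pi\le C\|\Pi\|_r\,U$ in $Q_{r/8}$.
\end{theorem}

\begin{proof}
Assume first that $b$ is smooth. Then solutions are smooth, and $\Pi$ is positive and bounded.

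{\em Step 1: Doubling.} Let
$$
M(r,t)=\int\Pi(t,x)\sech(x/r)\,dx,\qquad I(r,t)=\int\Pi(t,x)e^{-\Lambda x^2/4r^2}dx .
$$
Since $|\sech''|\le\sech$, we have
\begin{equation}\label{Mt}
|\partial_tM(r,t)|\le\Lambda r^{-2}M(r,t).
\end{equation}
Put $n=\Lambda^2$. The function $\varphi=\tau^{-n/2}e^{-\Lambda x^2/4\tau}$ satisfies $\partial_\tau\varphi\le b\,\partial_x^2\varphi$. Testing \eqref{lin} with $\varphi$, with $\tau$ running backwards, we obtain
\begin{equation}\label{It}
r^{-n}I(r,t)\ge\rho^{-n}I(\rho,t+r^2-\rho^2),\qquad 0<r\le\rho .
\end{equation}
Given $r$ and $t$, choose $\rho\ge r$ which maximizes $\rho^{-n}M(\rho,t)$. This is possible because $M(\rho,t)=O(\rho)$. Then $M(2\rho,t)\le2^nM(\rho,t)$. By \eqref{Mt}, $M(2\rho,s)\le CM(\rho,s)$ for $s\in[t-\rho^2,t]$.

As $\sech y\le2e^{-|y|/2}\sech(y/2)$, at least half of $M(\rho,s)$ comes from a region $|x|\le C\rho$. Hence $I(\rho,s)\ge cM(\rho,t)$ for these $s$. For $0<\ve\le1$, \eqref{It} and the choice of $\rho$ now give
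$$
I(\ve r,t)\ge c(\ve r/\rho)^nM(\rho,t)\ge c\,\ve^nM(r,t).
$$
For small $\ve$, the region $|x|>r$ contributes at most $e^{-\Lambda/8\ve^2}M(r,t)$ to $I(\ve r,t)$. Fixing $\ve$ small enough, we find
$$
\int_{-r}^r\Pi(t,x)\,dx\ge cM(r,t)\qquad(r>0,\ t\le0).
$$
In particular $M(2r,t)\le CM(r,t)$.

To work at a given scale, we rescale it to $1$ and multiply $\Pi$ by a constant so that $M(1,0)=1$. Then
\begin{equation}\label{mass}
c\le\int_{-1}^1\Pi(t,x)\,dx\le\int_{-4}^4\Pi(t,x)\,dx\le C,\qquad-16\le t\le0 .
\end{equation}
For a solution $U$ and a cut-off function $\zeta$ we have
\begin{equation}\label{cut}
\partial_t(\zeta U)-\partial_x^2(b\zeta U)=(\zeta_t+b\zeta_{xx})U-2\partial_x(b\zeta_xU).
\end{equation}
Take $U=\Pi$ and $0\le\zeta\in C_c^\infty(-4,4)$ with $\zeta=1$ on $[-2,2]$, and test with $\cR(\zeta\Pi)$. All terms except $\iint b\zeta^2\Pi^2$ are bounded by \eqref{mass}. So $\|\Pi\|_2\le C$. Undoing the normalization, we see that $\|\Pi\|_r$ and $[\Pi]_r$ are both comparable to $M(r,0)/r$. Since $\Pi=1$ at time $-R^2$, \eqref{Mt} completes the proof of (a).

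{\em Step 2: Oscillation decay.} We return to the normalization \eqref{mass}. For $(t,x)\in Q_1$ let $g(s,y)$ be the Dirichlet Green function of \eqref{lin} on $(-3,3)$ from $(s,y)$ to $(t,x)$, extended by zero for $s>t$. Away from $(t,x)$ it is a non-negative solution of $g_s+bg_{yy}=0$. Put $k(t,x)=g(-9,0)$.

The Krylov--Safonov Harnack inequality \cite{KS} bounds such a solution on an interior cylinder by a constant times its infimum on an earlier one. The constant depends only on $\Lambda$ and the geometry. Applied along chains of cylinders that avoid $Q_1$, it gives
$$
\sup_{Q_{5/2}\setminus Q_{3/2}}g\le Ck(t,x),\qquad\inf_{|y|\le1}g(-15,y)\ge c\,k(t,x).
$$
For compactly supported $v$ we have $\iint v_sv_{yy}=0$, so $\|v_{yy}\|_{L^2}\le\Lambda\|v_s+bv_{yy}\|_{L^2}$. By localization and interpolation, the norm of $g_y$ in $L^2(Q_2\setminus Q_{7/4})$ is therefore at most $Ck(t,x)$.

Now use \eqref{cut} with $\zeta=1$ on $Q_{7/4}$ and $\zeta=0$ near the parabolic boundary of $Q_2$. Green's formula gives
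$$
|U|\le Ck\|U\|_2\quad\text{in }Q_1.
$$
For a solution $U\ge0$ in $Q_4$, the lateral boundary terms in Green's formula are non-negative, so
\begin{equation}\label{low}
U\ge c\,k\int_{-1}^1U(-15,y)\,dy\quad\text{in }Q_1 .
\end{equation}
For $U=\Pi$ these estimates show that $ck\le\Pi\le Ck$ in $Q_1$. Hence $|U/\Pi|\le C\|U\|_2$ in $Q_1$. Rescaling \eqref{low} from $Q_4$ to $Q_{r/2}$ gives (c).

If $0\le U/\Pi\le1$ in $Q_4$, we apply \eqref{low} to $U$ and to $\Pi-U$. By \eqref{mass} one of the two integrals is bounded below. So the oscillation of $U/\Pi$ on $Q_1$ is at most $1-c$. Iterating this over the scales, for real and imaginary parts separately, gives (b).

{\em Step 3: Measurable $b$.} Let $b_j$ be mollifications of $b$. Then $\Pi_{b_j}\to\Pi_b$, which gives (a). For (b), add to $U$ the solution from Lemma \ref{L2} with coefficient $b_j$ and $f=(b_j-b)U1_{Q_r}$. The sum solves \eqref{lin} for $b_j$ and tends to $U$ in $L^2(Q_r)$.

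For (c), take mollifiers $\rho_j$ supported in $\{t>0\}$. Then $U_j=\rho_j*U\ge1$ solves \eqref{lin} in $Q_{r/2}$ with the smooth coefficient $\rho_j*(bU)/U_j$. We glue this coefficient to $\rho_j*b$ outside $Q_{r/2}$ by a cut-off function and let $j\to\infty$.
\end{proof}

The oscillation decay is stable under complex perturbations of the coefficient, uniformly in the number of scales. A similar mechanism underlies Ruelle's theorem on the analyticity of Lyapunov exponents \cite{Ru}.

\begin{proposition}\label{complex}
There are $\theta\in(0,\frac18]$, $\delta\in(0,\frac12)$ and $C>0$ with the following property. If $b$ is as in Theorem \ref{quot} with $R=\theta^{-J}$, $J\in\mathbb N$, and $|\zeta-1|<\delta$, then
$$
0<\|\Pi_{\zeta b}\|_1\le C\,\big|[\Pi_{\zeta b}]_1\big| .
$$
\end{proposition}

\begin{proof}
Write $\Pi=\Pi_b$ and $\Pi'=\Pi_{\zeta b}$. For a small $\eta\in(0,1)$, fixed below, we show that for each $r=\theta^jR$, $j\ge0$, there is a $d\ne0$ with
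\begin{equation}\label{ind}
\|\Pi'-d\,\Pi\|_r\le\eta|d|\,\|\Pi\|_r .
\end{equation}
The difference $\Pi'-\Pi$ solves the equation of Lemma \ref{L2} with coefficient $\zeta b$ and $f=(\zeta-1)(b\Pi-b_\infty)$. So $\|\Pi'-\Pi\|_R\le C\delta$. By Theorem \ref{quot}(a), \eqref{ind} holds for $r=R$ and $d=1$ if $\delta$ is small compared with $\eta$.

Assume \eqref{ind} for some $r$. Let $U'$ be the solution from Lemma \ref{L2} with coefficient $b$ and $f=(\zeta-1)b\Pi'1_{Q_r}$. Then $\|U'\|_r\le C\delta|d|\|\Pi\|_r$, and $U=\Pi'-d\,\Pi-U'$ solves \eqref{lin} in $Q_r$. Theorem \ref{quot}(a),(b) gives a $d'$ with $|d'|\le C(\eta+\delta)|d|$ and
$$
\|\Pi'-(d+d')\Pi\|_{\theta r}\le(C\theta^\alpha\eta+C_\theta\delta)\,|d|\,\|\Pi\|_{\theta r}.
$$
Choose $\theta$ with $C\theta^\alpha\le\frac14$. Next choose $\eta$ so small that $|d'|\le|d|/2$ for $\delta\le\eta$ and that $\eta\|\Pi\|_1\le\frac12[\Pi]_1$. Finally, choose $\delta$ so small that also $C_\theta\delta\le\eta/4$. Then \eqref{ind} holds for $\theta r$ with $d+d'$.

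For $r=1$ we obtain $|[\Pi']_1|\ge\frac12|d|[\Pi]_1>0$ and $\|\Pi'\|_1\le2|d|\|\Pi\|_1\le C|d|[\Pi]_1$.
\end{proof}

\section{Properties of the Solutions of the Frozen System}

\begin{theorem}[Liouville property]\label{liouville}
Every measurable distributional solution $A:\R^2_-\to\cM$ of \eqref{frozen} is constant.
\end{theorem}

\begin{proof}
By scaling it suffices to show that $A$ is constant on $Q_1$. Put $a=1/m(A)$ and $G(z)=G_A(z)$. Multiplying \eqref{frozen} by $z$, we get
\begin{equation}\label{Gz}
\partial_tG(z)=\partial_x^2\big(za\,G(z)\big).
\end{equation}
This holds for $z\in\Gamma$, and by analytic continuation for all $z\in\C\setminus K$. Since $[G(z)]_1=G_{[A]_1}(z)\ne0$, the function
$$
F(z)=G(z)/[G(z)]_1\in L^2(Q_1)
$$
is holomorphic in $\C\setminus K$. It is bounded near infinity, and $F(0)=1$. We will continue it across $K$.

Let $a_R=a$ in $Q_R$ and $a_R=1$ elsewhere. Choose $\Lambda$ so that $\Lambda^{-1}\le\lambda a_R\le\Lambda$ for all $\lambda\in[\lambda_-/2,2\lambda_+]$. With $\theta$ and $\delta$ from Proposition \ref{complex}, let
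$$
D=\{\lambda\zeta:\ \lambda_-/2\le\lambda\le2\lambda_+,\ |\zeta-1|<\delta\}.
$$
This is a convex open neighborhood of $K$. By that proposition the functions
$$
F_R(z)=\Pi_{za_R}/[\Pi_{za_R}]_1\in L^2(Q_1),\qquad R=\theta^{-J},
$$
are holomorphic in $D$ and bounded uniformly in $J$.

Let $z\in(\lambda_-/2,\lambda_-)$ and $\Pi=\Pi_{za_R}$. Then $1\le G(z)\le C_z$, and by \eqref{Gz} the functions $G(z)$ and $\Pi$ solve the same equation in $Q_R$. Theorem \ref{quot}(c) gives $\|\Pi\|_1\le C_z\|\Pi\|_R$. Part (b) of the same theorem then gives numbers $d_R$ with $\|G(z)-d_R\Pi\|_1\le C_zR^{-\alpha}$. Hence $F_R(z)\to F(z)$ for these $z$.

Fix $\varphi\in L^2(Q_1)$. By Vitali's theorem, $\int F_R\varphi$ converges in $D$ to a holomorphic function. It coincides with $\int F\varphi$ on the connected set $D\setminus K$. So $\int F\varphi$ extends to a bounded entire function and is constant. We conclude that $F\equiv1$, that is, $A=[A]_1$ in $Q_1$.
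\end{proof}

\begin{definition}
A measurable map $A:Q_r\to\cM$ is an {\em $\ve$-solution} in $Q_r$ if
$$
\partial_t(A+e_1)=\partial_x^2\big(B(A)+e_2\big)
$$
for some $e_1,e_2\in L^2(Q_r;\HH)$ with $\|e_1\|_r+\|e_2\|_r\le\ve$. We write $\Phi(r)=\|A-[A]_r\|_r$.
\end{definition}

Both notions are invariant under parabolic scaling, and $\Phi\le\operatorname{diam}\cM$.

\begin{corollary}\label{small}
For every $\delta>0$ there is an $n\in\mathbb N$ such that each $n^{-3}$-solution in $Q_r$ satisfies $\Phi(r/n)\le\delta$.
\end{corollary}

\begin{proof}
Otherwise there are $n^{-3}$-solutions $A_n$ in $Q_n$ with $\|A_n-[A_n]_1\|_1>\delta$. Their errors have $L^2(Q_n)$-norm $O(n^{-3/2})$. We apply Proposition \ref{comp} with $h_n=0$ and $P=\kappa=1$. Along a subsequence the errors tend to zero in $L^2$ for almost every $z\in\Gamma$. This gives admissibility for those $z$, and for all $z$ by equicontinuity. So a subsequence of $A_n$ converges strongly on every $Q_R$. The limit is a nonconstant solution of \eqref{frozen} in $\R^2_-$, which contradicts Theorem \ref{liouville}.
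\end{proof}

Once the oscillation is small, we can freeze the coefficient. The argument is of the type used in partial regularity theory, see e.g.\ \cite{DM}.

\begin{proposition}[Freezing of the coefficient]\label{freeze}
There is a $C_1=C_1(K)$ such that, for $0<\theta\le\frac14$, every $\ve$-solution in $Q_r$ satisfies
$$
\Phi(\theta r)\le C_1\theta\,\Phi(r)+C_\theta\big(\Phi(r)^{4/3}+\ve\big).
$$
\end{proposition}

\begin{proof}
Let $r=1$, $\Phi=\Phi(1)$ and $A'=[A]_1$. Take $L$ from Lemma \ref{mono} and use the scalar product $\langle\cdot,\cdot\rangle_{A'}$. Put $b=1/m(A)$ and $b'=1/m(A')$. Then $\|b-b'\|_{L^2(Q_1)}\le C\Phi$ and $\|b-b'\|_{L^6(Q_1)}\le C\Phi^{1/3}$.

The functions $u=A-A'+e_1$ and $w=bL(A-A')+e_2$ satisfy $u_t=w_{xx}$. Fix $\chi\in C_c^\infty(-1,1)$ with integral one, and define $\phi$ by $\phi_x=u$ and $\int\phi\chi\,dx=-\int_{-1}^t\int w\chi'\,dx\,ds$. Then $\phi_t=w_x$, so
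$$
\phi_t=\partial_x(bL\phi_x+e),\qquad\|e\|_1\le C\ve,\qquad\|\phi\|_1+\|\phi_x\|_1\le C(\Phi+\ve).
$$
Since $L$ is coercive, testing with $\zeta^2v$ shows that every solution of $v_t=\partial_x(bLv_x+f)$ satisfies
\begin{equation}\label{cacc}
\|v_x\|_\rho\le C\big(\rho^{-1}\|v\|_{2\rho}+\|f\|_{2\rho}\big).
\end{equation}

Let $f=((b-b')L\phi_x+e)1_{Q_1}$. By H\"older's inequality, $\|f\|_{L^{3/2}}\le C(\Phi^{4/3}+\ve)$. Define $\psi$ through its Fourier transform in $x$,
$$
\hat\psi(t,\xi)=\int_{-1}^te^{-(t-s)\xi^2b'L}\,i\xi\hat f(s,\xi)\,ds .
$$
As $\|e^{-sL}\|\le e^{-cs}$, we have $\|\psi(t)\|_{L^2}\le C\int_{-1}^t(t-s)^{-3/4}\|f(s)\|_{L^1}ds$. Since $s^{-3/4}\in L^{6/5}(0,1)$, Young's inequality gives $\|\psi\|_1\le C(\Phi^{4/3}+\ve)$.

The difference $v=\phi-\psi$ solves $v_t=b'Lv_{xx}$ in $Q_1$. The energy estimate behind \eqref{cacc} applies to all its derivatives. By Sobolev's embedding, those of order at most two are bounded in $Q_{1/2}$ by $C(\Phi+\ve)$. So there are $c_0,c_1\in\HH$ with
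$$
|c_1|_\HH\le C(\Phi+\ve),\qquad|v-c_0-c_1x|_\HH\le C\theta^2(\Phi+\ve)\quad\text{in }Q_{2\theta}.
$$
We apply \eqref{cacc} to $\phi-c_0-c_1x$, whose inhomogeneity is $e+(b-b')Lc_1$. This yields
$$
\|\phi_x-c_1\|_\theta\le C\theta\,\Phi+C_\theta(\Phi^{4/3}+\ve).
$$
Finally, $\Phi(\theta)\le C\|\phi_x-c_1\|_\theta+C\|e_1\|_\theta$.
\end{proof}

\begin{theorem}[H\"older estimate]\label{holder}
Let $0<\beta<1$. If $A$ is a $C_0r^\beta$-solution in $Q_r$ for every $r\le r_0$, then $\Phi(r)\le Cr^\beta$ for $r\le r_0$, where $C$ depends only on $K$, $\beta$, $C_0$ and $r_0$.
\end{theorem}

\begin{proof}
Fix $\beta'\in(\beta,1)$. Choose $\theta$ with $C_1\theta\le\frac12\theta^{\beta'}$ and then $\delta$ with $C_\theta\delta^{1/3}\le\frac12\theta^{\beta'}$. Whenever $\Phi(r)\le\delta$, Proposition \ref{freeze} gives
\begin{equation}\label{iter}
\Phi(\theta r)\le\theta^{\beta'}\Phi(r)+C_\theta C_0r^\beta .
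\end{equation}
By Corollary \ref{small}, $\Phi(r)\le\delta$ for all $r\le r_1$, where $r_1>0$ depends only on the listed quantities. Iterating \eqref{iter} from $r_1$ proves the claim.
\end{proof}

\section{Proof of Theorem 1.1}

We write $a=\ell^2/2$ and $\kappa=\sigma^2/2$. The problem then reads
\begin{equation}\label{sde}
dX=\sqrt{2aV}\,dW-aV\,dt,\qquad a\,\E[V_t|X_t]=\kappa .
\end{equation}
Put $a_-=\inf\kappa/\lambda_+$ and $a_+=\sup\kappa/\lambda_-$. For a bounded progressively measurable process $Y$, extended by zero to negative times, let $Y^\delta_t=\delta^{-1}\int_{t-\delta}^tY_s\,ds$. This process is adapted and Lipschitz in $t$, and $Y^\delta\to Y$ almost everywhere as $\delta\to0$.

\subsubsection*{The approximate problem.}
We discretize time by a random clock, as in Carr's randomization method \cite{Ca}. Let $h>0$. On a product extension of $\Omega$, let $N$ be an independent Poisson process of rate $1/h$ with jump times $\tau_1<\tau_2<\dots$, and put $\tau_0=0$. On $(\tau_{k-1},\tau_k]$ we let $X$ solve the stochastic equation in \eqref{sde} with a Lipschitz function $a=a^k:\R\to[a_-,a_+]$, to be chosen. Define
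$$
\mu^k[Y](dx)=\frac1h\,\E\int_{\tau_{k-1}}^{\tau_k}Y_t1_{\{X_t\in dx\}}\,dt,\qquad\kappa^k=\frac1h\int_{(k-1)h}^{kh}\kappa\,dt,
$$
and $\mu^0[Y]=\E[Y_0;X_0\in dx]$. Since $N_t-t/h$ is a martingale, $\mu^k[Y]=\E[Y_{\tau_k};X_{\tau_k}\in dx]$ for continuous adapted $Y$. If $Y$ and $\dot Y$ are bounded, It\^o's formula therefore gives
\begin{equation}\label{step}
\mu^k[Y]-\mu^{k-1}[Y]=h(\partial_x^2+\partial_x)\big(a^k\mu^k[VY]\big)+h\mu^k[\dot Y].
\end{equation}

\begin{lemma}\label{approx}
The measures $\mu^k[Y]$, $k\ge1$, have bounded densities. The $a^k$ can be chosen so that $e^k=a^k\mu^k[V]-\kappa^k\mu^k[1]$ satisfies $\|e^k\|_{L^1}+\|e^k\|_{L^2}\le h$ for all $k$.
\end{lemma}

\begin{proof}
Suppose that $a^1,\dots,a^{k-1}$ are fixed. Let $a=a^k$ range over all Lipschitz functions with values in $[a_-,a_+]$. The measures $\mu^k[1]$ then form a tight family, because the coefficients are bounded.

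For $Y$ as in \eqref{step} put $f=a\mu^k[VY]$. Both $f$ and $f''+f'$ have total variation bounded independently of $a$. From $f=\cR(f+f'-(f''+f'))$ we see that $f$ is bounded in $L^\infty\cap BV$. By tightness, $f$ stays in a compact subset of $L^1(\R)$. The choice $Y=1$ gives a bound on the densities which is independent of $a$, and compactness of $f_1=a\mu^k[V]$. For $Y=(1/V)^\delta$ we have
$$
\|a\mu^k[VY]-a\mu^k[1]\|_{L^1}\le\frac{a_+}h\,\E\int_0^{\tau_k}|V_tY_t-1|\,dt\to0\qquad(\delta\to0),
$$
uniformly in $a$. So $f_2=\kappa^ka\mu^k[1]$ also stays in a compact subset of $L^1(\R)$.

Let $\eta_\ve(x)=e^{-|x|/\ve}/(2\ve)$ and $\Psi(a)=(\eta_\ve*f_2)/(\eta_\ve*f_1)$. The set
$$
\{a\in C(\R):\ a_-\le a\le a_+,\ \operatorname{Lip}a\le2a_+/\ve\}
$$
is convex and compact for locally uniform convergence, and $\Psi$ maps it into itself. By the stability of stochastic equations with Lipschitz coefficients, $a\mu^k[V]$ and $a\mu^k[1]$ depend continuously on $a$ in the weak topology. By compactness they do so in $L^1$. Thus $\Psi$ is continuous and has a fixed point $a$ by the Schauder--Tychonoff theorem. For this $a$,
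$$
a\,e^k=af_1-f_2=a(f_1-\eta_\ve*f_1)-(f_2-\eta_\ve*f_2).
$$
The compact sets above do not depend on $\ve$. Hence $e^k\to0$ in $L^1$ as $\ve\to0$, and also in $L^2$ by the bound on the densities.
\end{proof}

\subsubsection*{Long time existence.}
Take $h=1/n$ and denote the resulting process by $X^n$. Let $p_n[Y]$, $a_n$, $\kappa_n$ and $e_n$ be the functions of $(t,x)$ which equal $\mu^k[Y]$, $a^k$, $\kappa^k$ and $e^k$ for $t\in((k-1)h,kh]$. Put $P_n=p_n[1]$. By disintegration there is a measurable map $A_n$ with values in $\cM$ such that
\begin{equation}\label{An}
p_n\Big[\frac1{V-z}\Big]=P_nA_n(z),\qquad a_np_n\Big[\frac V{V-z}\Big]=(\kappa_nP_n+e_n)B(A_n)(z),
\end{equation}
and $p_n[V]=P_nm(A_n)$. We pass to subsequences without further mention, and write $S_T=(0,T)\times\R$.

{\em Step 1: The total density.} Test \eqref{step} for $Y=1$ with $\cR\mu^k[1]$. Writing $\|\mu\|_{-1}^2=\int\cR\mu\,d\mu$, we obtain
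$$
\tfrac12\|\mu^k[1]\|_{-1}^2-\tfrac12\|\mu^{k-1}[1]\|_{-1}^2+h\int a^k\mu^k[V]\,\mu^k[1]\,dx\le Ch .
$$
So $P_n$ is bounded in $L^2(S_T)$ for every $T$, and $P_n\rightharpoonup P$. Since $\kappa_n\to\kappa$ boundedly and a.e., $\kappa_nP_n+e_n\rightharpoonup\kappa P$. By \eqref{step} the sequence $(P_n,\kappa_nP_n+e_n)$ is exact. Lemma \ref{divcurl} gives $\int\zeta^2\kappa_n(P_n-P)^2\to0$. Thus $P_n\to P$ in $L^2_{\rm loc}$ and, by tightness, in $L^1(S_T)$.

{\em Step 2: The conditional law.} Fix $z\in\Gamma$ and a rectangle $O\Subset S_T$, and let $Y=1/(V-z)$. For each $\delta>0$, the sequence $(p_n[Y^\delta],a_np_n[VY^\delta])$ is exact by \eqref{step}. Moreover,
$$
p_n[\,|Y-Y^\delta|\,]\le CP_n,\qquad\limsup_{n\to\infty}\int_Op_n[\,|Y-Y^\delta|\,]\le\E\int_0^T|Y_t-Y^\delta_t|\,dt .
$$
By Step 1 the functions $P_n^2$ are equi-integrable on $O$. So these errors are small in $L^2(O)$ for small $\delta$ and large $n$. In view of \eqref{An}, the sequence $(PA_n(z),\kappa PB(A_n)(z))$ is admissible.

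Let $A$ be a weak limit of $A_n$. Proposition \ref{comp} gives $P(A_n-A)\to0$ in $L^2_{\rm loc}$. Define $a=\kappa/m(A)$. Since $a_nP_n=(\kappa_nP_n+e_n)/m(A_n)$, we conclude that
\begin{equation}\label{conv}
p_n[V]\to m(A)P\quad\text{and}\quad|a_n-a|P_n\to0\qquad\text{in }L^1(S_T).
\end{equation}

{\em Step 3: The process.} The laws of $X^n$ are tight in $C([0,\infty))$. By \cite{JM1}, the laws $\Q_n$ of $(\omega,X^n)$ then converge stably along a subsequence to a measure $\Q$ with first marginal $\mathbb P$. This means that integrals of bounded measurable functions which are continuous in the second variable converge. The property that $(\cF_t)$-martingales remain martingales passes to the limit. In particular, $W$ is a Brownian motion under $\Q$.

Since $hN_t\to t$ locally uniformly in probability, \eqref{conv} gives for $\psi\in C_c((0,\infty)\times\R)$
$$
\E_\Q\int\psi(t,X_t)\,dt=\iint\psi P,\qquad\E_\Q\int V_t\,\psi(t,X_t)\,dt=\iint\psi\,m(A)P .
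$$
So $\E[V_t|X_t]=m(A(t,X_t))$ for almost every $t$, which is \eqref{e2}.

Given $\ve>0$, choose a Lipschitz function $\tilde a$ with values in $[a_-,a_+]$ and $\int_{S_T}|a-\tilde a|P\le\ve^2$. By \eqref{conv},
$$
\limsup_{n\to\infty}\E\int_0^T\big|a^{N_t+1}(X^n_t)-\tilde a(t,X^n_t)\big|\,dt\le\ve^2 .
$$
For $t\le T$ and $\ve\le1$, the defect
$$
\Delta=X_t-X_0-\int_0^t\sqrt{2\tilde a(s,X_s)V_s}\,dW_s+\int_0^t\tilde a(s,X_s)V_s\,ds
$$
therefore satisfies $\limsup\E_{\Q_n}|\Delta|\le C\ve$. In the stochastic integral, replace $\sqrt V$ by an elementary process and $\tilde a(s,X_s)$ by its values on a fine time grid. By It\^o's isometry this approximates $\Delta$ in $L^2$, uniformly under $\Q$ and all $\Q_n$, by functions which are continuous in the path. Hence $\E_\Q(|\Delta|\wedge1)\le C\ve$. Replacing $\tilde a$ by $a$ changes $\Delta$ by at most $C\ve$ in $L^1(\Q)$. As $\ve$ is arbitrary, \eqref{e1} holds with $\ell=\sqrt{2a}$. This proves (a).

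\subsubsection*{H\"older continuity.}
Consider any weak solution under the assumptions of (b). By \eqref{sde} the marginals of $X$ solve $\partial_tP=(\partial_x^2+\partial_x)(\kappa P)$. Since $\kappa$ is smooth, they have a smooth density $P$ for $t>0$. It is positive by the strong maximum principle. Let $p[Y]$ be the density of $\E[Y_t;X_t\in dx]\,dt$, and let $A(t,x)\in\cM$ be the transform of the conditional law of $V_t$ given $X_t=x$. Then $a=\kappa/m(A)$ almost everywhere.

Let $(t_0,x_0)$ vary in a compact subset of $(0,\infty)\times\R$; the constants below are uniform on this set. Put $\kappa_0=\kappa(t_0,x_0)$. For small $r$ let $t_1=t_0-r^2/\kappa_0$, and freeze the variance by setting $Y=1/(V_{t_1}-z)$. As $Y$ is $\cF_{t_1}$-measurable, It\^o's formula gives
\begin{equation}\label{fr}
\partial_tp[Y]=(\partial_x^2+\partial_x)\big(a\,p[VY]\big),\qquad t>t_1 .
\end{equation}
With $\varrho(t,x)=\E[\,|V_t-V_{t_1}|\ |\ X_t=x]$ we have, uniformly in $z\in\Gamma$,
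$$
p[Y]=P\,(A+O(\varrho)),\qquad a\,p[VY]=\kappa P\,(B(A)+O(\varrho)).
$$
By Jensen's inequality and \eqref{mom}, $\int\varrho^qP\,dx\le Cr^{1+q\beta}$ for $t_1<t<t_0$.

We pass to the coordinates $(\kappa_0(t-t_0),x-x_0)$. Since $P$ is bounded below on $Q_r$ and $q\ge2$, we get $\|\varrho\|_r\le Cr^\beta$. On $Q_r$ the functions $P$ and $\kappa$ differ from constants by $O(r)$. The first order term in \eqref{fr} is the second $x$-derivative of a function of size $O(r)$. Dividing \eqref{fr} by $\kappa_0P(t_0,x_0)$, we see that $A$ is a $C_0r^\beta$-solution in $Q_r$ for all $r\le r_0$.

By Theorem \ref{holder}, the mean oscillation of $A$ on parabolic cylinders of radius $r$ is $O(r^\beta)$, locally uniformly. This is Campanato's characterization of $C^{\beta/2,\beta}_{\rm loc}$, see \cite[Chapter IV]{Li}. Hence $m(A)$ and $\ell=\sigma\,m(A)^{-1/2}$ have representatives in that space. This proves (b).

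\subsubsection*{Strong solutions.}
Let $\beta\ge\frac12$. Since $X_t$ has a density, we may replace $\ell$ by its continuous representative. We use the argument of Yamada and Watanabe in the form of \cite{JM2}. Disintegrate $\Q=\mathbb P(d\omega)\Q_\omega(dx)$. Preservation of martingales means that $\Q_\omega(E)$ is $\cF_t$-measurable whenever $E$ depends only on the path up to time $t$. The measure $\mathbb P(d\omega)\Q_\omega(dx)\Q_\omega(dx')$ has the same property. Under it, the coordinates $X$ and $X'$ both solve \eqref{e1}, with the same $\ell$, $V$, $W$ and $X_0$.

For any two such solutions, $Z=e^{X-X_0}-e^{X'-X_0}$ is a continuous martingale with $Z_0=0$. On an interval $[t_1,t_2]\subset(0,\infty)$ both paths stay in a compact set. There (b) gives $d\langle Z\rangle_t\le C|Z_t|\,dt$ with a finite random constant. Hence
$$
\int_{t_1}^{t_2}1_{\{Z_t>0\}}Z_t^{-1}\,d\langle Z\rangle_t<\infty .
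$$
By the occupation times formula, the local time of $Z$ at zero does not increase on $[t_1,t_2]$; this is Le Gall's criterion, see \cite[Lemma IX.3.3]{RY}. The local time is continuous in $t$, so it vanishes identically. Tanaka's formula now gives $\E|Z_t|=0$.

Thus $X=X'$, which is pathwise uniqueness for the given $\ell$. In particular, $\Q_\omega$ is a Dirac measure for almost every $\omega$, and $X$ is $(\cF_t)$-adapted. This proves (c). \hfill$\square$

\end{document}
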